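\documentclass[10pt]{amsart}
\usepackage{amssymb, latexsym}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section} \numberwithin{thm}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Bes}{\dot{B}^{0}_{2,\infty}}

\begin{document}

\title[Non-uniqueness for the defocusing $L^2$-critical NLS]
{Unstable self-similar solutions and non-uniqueness at the critical
scaling for the defocusing $L^2$-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing $L^2$-critical nonlinear Schr\"odinger
equation on $\R^d$, $d\geq2$, has infinitely many solutions with the datum
$a|x|^{-d/2}$, for every large $a$. For the cubic equation on $\R^2$ this
datum is $a/|x|$. It lies in the critical Besov space $\Bes$, and it may be
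cut off at infinity. Consequently uniqueness fails on a dense subset of
$H^s$ for every $s<0$. We also prove that the flow on $L^2$ can amplify a
perturbation by a factor exponential in the mass. Both results come from
the linear instability of large self-similar solutions. The main difficulty
is that the linearized operator has no finite Morse index. We overcome it by
an instability criterion which needs only one test function.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the defocusing $L^2$-critical Schr\"odinger equation on
$\R^d$, $d\geq2$,
\begin{equation}\label{Eqn:NLS}
iu_t+\Delta u=F(u):=|u|^pu,\qquad p:=\frac4d,
\end{equation}
with $u(0)=u_0$. It is the cubic equation when $d=2$. Both the equation and
the mass $\|u(t)\|_{L^2}^2$ are invariant under the scaling
\begin{equation}\label{Eqn:Scaling}
u^\lambda(t,x):=\lambda^{-d/2}u(\lambda^{-2}t,\lambda^{-1}x).
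\end{equation}
Throughout the paper
\[
q:=p+2=\frac{2(d+2)}d,\qquad \sigma:=\frac2q=\frac d{d+2}.
\]
Besides the Sobolev spaces $H^s$ and $\dot H^s$ we use the Besov space
$\Bes$, which contains $L^2$ and has the scale-invariant norm
\[
\|f\|_{\Bes}:=\sup_{r>0}\|\widehat f\|_{L^2(r\leq|\xi|\leq2r)}.
\]
If $u_0\in L^2$, then by \cite{CW1} there is a unique local solution in
$C_tL^2_x\cap L^q_{t,x}$ of the integral equation
\begin{equation}\label{Eqn:Duhamel}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt',
\end{equation}
and its mass is conserved.

Much work has gone into finding how rough a large datum can be. For $d=2$,
Bourgain \cite{Bo} obtained global well-posedness in $H^s$ for
$s>\frac35$. The $I$-method, together with resonant decompositions
\cite{CKSTT} and Morawetz estimates \cite{CGT}, lowered this threshold, and
Colliander and Roy \cite{CR} reached $s>\frac13$. The value $s=0$ was
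attained in \cite{KTV} for radial data, and by Dodson \cite{D1,D2} in
general; see \cite{Wa} for a recent new proof. Dodson's theorem states that
every $L^2$ solution is global and satisfies
$\|u\|_{L^q(\R\times\R^d)}\leq C(\|u_0\|_{L^2})$.

Two questions remain at this point. Is $L^2$ the true limit of the large
data theory, or does the defocusing sign still determine the solution in a
slightly larger critical space? Inside $L^2$, is the flow stable with
constants that are polynomial in the mass? We show that uniqueness breaks
down as soon as the mass diverges logarithmically, and that there is no
polynomial stability estimate.

We call $u$ a \textit{solution on $(0,T]$ with datum
$u_0\in\mathcal S'(\R^d)$} if
\[
\|u\|_{X(T)}:=\sup_{0<t\leq T}\|u\|_{L^q([t/4,t]\times\R^d)}<\infty
\]
and \eqref{Eqn:Duhamel} holds. The first condition implies
$F(u)\in L^1_tL^{q'}_x((0,T]\times\R^d)$. Thus the nonlinearity is an
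ordinary function, and the integral in \eqref{Eqn:Duhamel} converges
absolutely in $\dot H^{-\sigma}$. Away from $t=0$ such a solution belongs
to the usual uniqueness class $L^q_{t,x}$. Let
\[
u_*(x):=a|x|^{-d/2},\qquad a>0.
\]
For small $a$ this datum has exactly one small solution (Proposition
\ref{prop:Small}). Our main result concerns large $a$.

\begin{thm}\label{Thm:Main}
Let $d\geq2$ and $k\geq1$. There is $a_0=a_0(d,k)$ such that the following
holds for all $a\geq a_0$. Let $u_0=u_*+g$ with $g\in\dot H^\sigma(\R^d)$;
the case $g=0$ is allowed. Then there are $T>0$ and solutions $u^\beta$ on
$(0,T]$, indexed by $\beta$ in a ball of $\R^k$ centered at $0$, which all
have the datum $u_0$ and satisfy:
\begin{enumerate}[(i)]
\item $u^\beta(t)\neq u^{\beta'}(t)$ for $\beta\neq\beta'$ and $0<t\leq T$.
The map $\beta\mapsto u^\beta-u^0$ is Lipschitz into $C([0,T];L^2)$.
\item $u^\beta-e^{it\Delta}u_0$ belongs to $L^\infty([0,T];\Bes)$, and to
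$C([0,T];\dot H^s)$ for $-\sigma\leq s<0$.
\item If $u_0$ is radial and $\beta\neq0$, then $u^\beta(t)$ is not radial
for any $t\in(0,T]$.
\end{enumerate}
\end{thm}

Fix a radial $\chi\in C_c^\infty(\R^d)$ equal to $1$ near the origin. The
theorem applies to $\chi u_*$. This datum has compact support, is smooth
away from one point, and lies in $\Bes$, in $L^r$ for $1\leq r<2$, and in
$H^s$ for all $s<0$. Requiring a solution to be a limit of smooth solutions
does not restore uniqueness.

\begin{cor}\label{Cor:Dense}
Let $s<0$ and $a\geq a_0(d,1)$. The data $u_0=\chi u_*+h$, $h\in H^1$, are
dense in $H^s(\R^d)$. For each of them there are $T>0$ and a continuum of
solutions in $C([0,T];H^s)$ with datum $u_0$. Each of these is the limit in
$C([0,T];H^s)$ of a sequence of solutions with Schwartz data.
\end{cor}

The same mechanism is visible at finite mass.

\begin{thm}\label{Thm:Exp}
Let $d\geq2$. There is $c>0$ such that, for every large $M$, there are
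solutions $u_1,u_2$ of \eqref{Eqn:NLS} with Schwartz data satisfying
\[
\|u_j(0)\|_{L^2}^2\leq M,\qquad \|u_j\|^q_{L^q([0,1]\times\R^d)}\leq M
\qquad(j=1,2),
\]
and
\[
\|u_1(0)-u_2(0)\|_{L^2}\leq e^{-cM},\qquad
\|u_1(1)-u_2(1)\|_{L^2}\geq c.
\]
\end{thm}

In particular the exponential loss in the standard stability estimate
(Proposition \ref{prop:Stab}) is optimal. We do not decide whether the
spacetime bound in Dodson's theorem can itself be taken polynomial in the
mass. The solutions of Theorem \ref{Thm:Main} are constructed only locally
in time, and the method does not apply to $d=1$.

Below $L^2$, the flow is known not to be uniformly continuous \cite{CCT},
and the cubic equation exhibits norm inflation \cite{Oh}. These results
compare solutions with different data. Non-uniqueness is known for the
periodic cubic equation in one dimension \cite{Ch,Pe}, for generalized
solutions so rough that the nonlinearity has to be defined by a limiting
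procedure. Small self-similar solutions were constructed in \cite{CW2}, and
radial self-similar solutions of the $L^2$-critical equation were studied by
ODE methods in \cite{KW}.

The idea of deriving non-uniqueness from an unstable self-similar solution
is due to Jia and \v{S}ver\'ak \cite{JS}, in the setting of the
Navier--Stokes equations. There it has been carried out with a force
\cite{ABC} and with computer assistance \cite{HWY}; see \cite{CP} for a
different construction with critical data. It has also been carried out for
the focusing heat equation \cite{GHLL} and the Keller--Segel system
\cite{LP}. The hard step is to prove that an unstable eigenvalue exists.
Our new contribution is this step for \eqref{Eqn:NLS}.

We now fix notation. We write $A\lesssim B$ for $A\leq CB$, and
$\langle x\rangle:=(1+|x|^2)^{1/2}$. From Section \ref{sec:Nonunique} on,
implicit constants may depend on $a$, except in Section \ref{sec:Profile},
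where we indicate their dependence. For a time interval $J$ we write
$L^r(J):=L^r(J\times\R^d)$ and $S(J):=C(J;L^2)\cap L^q(J)$. We set
\[
t_n:=4^{-n},\qquad I_n:=[t_{n+1},t_n],\qquad Df(x):=2^{d/2}f(2x).
\]
The real derivative of $F$ is
$F'(u)w=(1+\frac p2)|u|^pw+\frac p2|u|^{p-2}u^2\overline w$.

Here is the plan of the paper. Section \ref{sec:Pert} collects the
perturbation theory that we use. Section \ref{sec:Sim} recalls the
similarity variables and the mechanism of \cite{JS}. Two difficulties arise
in applying this mechanism to \eqref{Eqn:NLS}.

The first is that the linearized flow has no dissipation. We replace
parabolic compactness by local smoothing, which shows that the linearized
flow over one scale is a compact perturbation of an isometry. This gives a
spectral gap, and Theorem \ref{Thm:Main} follows by a fixed point argument
in Section \ref{sec:Nonunique}. In Section \ref{sec:Exp} we remove the
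smallest scales from these solutions and obtain Corollary \ref{Cor:Dense}
and Theorem \ref{Thm:Exp}.

The second is that the linearized operator contains $-\Delta-|y|^2$, which
is unbounded below. Instability criteria that count negative eigenvalues,
such as \cite{Gr}, are therefore unavailable. In Section \ref{sec:Profile}
we show that real growth rates correspond to singular values of a complex
symmetric Birman--Schwinger operator, so that one test function can detect
them. Far from the origin the profile looks like a one-dimensional standing
wave, and our test function oscillates in the transverse direction. The
growing mode is thus a transverse instability, of the kind studied for
solitary and periodic waves in \cite{RT,HSS}. On the torus, unstable
standing waves of the defocusing equation were recently used in \cite{FW}
to obtain exponential error growth for a numerical scheme.

\section{Summary of the perturbation theory of \cite{CW1} and \cite{CW2}}
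\label{sec:Pert}

The Sobolev and dispersive inequalities give
\begin{equation}\label{Eqn:Disp}
\|e^{it\Delta}f\|_{L^q}\lesssim\|f\|_{\dot H^\sigma},\qquad
\|e^{it\Delta}f\|_{L^q}\lesssim|t|^{-\sigma}\|f\|_{L^{q'}},\qquad
\|f\|_{\dot H^{-\sigma}}\lesssim\|f\|_{L^{q'}}.
\end{equation}
If $iw_t+\Delta w=f_1+f_2$ on $J$ and $t'\in J$, the Strichartz estimate
\cite{Ca} reads
\begin{equation}\label{Eqn:Str}
\|w\|_{S(J)}\lesssim\|w(t')\|_{L^2}+\|f_1\|_{L^{q'}(J)}
+\|f_2\|_{L^1(J;L^2)}.
\end{equation}
For a bounded interval $J$ and a ball $\Omega$, the local smoothing
estimate \cite{CS} reads
\begin{equation}\label{Eqn:Smooth}
\|e^{it\Delta}f\|_{L^2(J;H^{1/2}(\Omega))}\lesssim_{J,\Omega}\|f\|_{L^2}.
\end{equation}
With $\kappa:=\min(1,p)$ we have the pointwise bounds
\begin{equation}\label{Eqn:Pointwise}
\begin{aligned}
|F(u+w)-F(u)|&\lesssim(|u|+|w|)^p|w|,\\
|F'(u+w)-F'(u)|&\lesssim(|u|+|w|)^{p-\kappa}|w|^\kappa .
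\end{aligned}
\end{equation}
They will be combined with H\"older's inequality, using $(p+1)q'=q$.

The next proposition is standard; see for instance \cite{TVZ}. We recall
its proof because the size of the constant matters.

\begin{prop}[Stability]\label{prop:Stab}
There is $C_0=C_0(d)$ with the following property. Let $u\in L^q(J)$ solve
\eqref{Eqn:NLS}, in integral form, on $J=[t',t'']$, and let
$B:=\|u\|^q_{L^q(J)}$. Let $\zeta$ be a free solution with
$\epsilon:=\|\zeta\|_{L^q(J)}\leq e^{-C_0(1+B)}$. Then there is a solution
$\widetilde u\in L^q(J)$ with $\widetilde u(t')=u(t')+\zeta(t')$ and
\[
\|\widetilde u-u-\zeta\|_{S(J)}\leq e^{C_0(1+B)}\epsilon .
\]
Two solutions in $L^q(J)$ that agree at one time are equal.
\end{prop}

\begin{proof}
Cut $J$ into $O(1+B)$ consecutive intervals on each of which the $L^q$ norm
of $u$ is at most a small constant $\eta$. We solve
$ir_t+\Delta r=F(u+\zeta+r)-F(u)$, $r(t')=0$, on these intervals in turn.
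Let $\epsilon'$ be the sum of $\epsilon$ and the $L^2$ norm of $r$ at the
left endpoint of one of them. If $\epsilon'\leq\eta$, then \eqref{Eqn:Str}
and \eqref{Eqn:Pointwise} give a solution there by contraction, with $S$
norm $O(\epsilon')$. So $\epsilon'$ grows by a bounded factor at each step,
which proves the estimate. Uniqueness follows from the same inequalities,
used on intervals where both solutions are small.
\end{proof}

We will often sum the dilates of one function. Let
$f\in\dot H^\sigma\cap\dot H^{-\sigma}$. Then
$\|D^nf\|_{\dot H^s}=2^{ns}\|f\|_{\dot H^s}$ for $|s|\leq\sigma$, so the
$L^2$ norm of $\widehat{D^nf}$ on $2^j\leq|\xi|\leq2^{j+1}$ is
$O(2^{-\sigma|j-n|})$. Hence, uniformly in $\mathcal I\subset\mathbb Z$,
\begin{equation}\label{Eqn:Sums}
\Big\|\sum_{n\in\mathcal I}D^nf\Big\|_{\Bes}\lesssim_f1,\qquad
\Big\|\sum_{n\in\mathcal I}D^nf\Big\|^2_{L^2}\lesssim_f\#\mathcal I .
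\end{equation}
Let $\phi(x):=(\chi(x)-\chi(2x))u_*(x)$, which is in $C_c^\infty$. Since
$Du_*=u_*$, we have
\begin{equation}\label{Eqn:Phi}
\chi u_*=\sum_{n\geq0}D^n\phi,\qquad
(1-\chi)u_*=\sum_{n<0}D^n\phi\in\dot H^\sigma .
\end{equation}
We also note that $\|D^n\phi\|_{L^{q'}}=2^{-n\sigma}\|\phi\|_{L^{q'}}$.

The following variant of the theory of \cite{CW2} shows that our class of
solutions is well behaved for small data. It is not used in the proofs.

\begin{prop}[Small data]\label{prop:Small}
There is $\delta>0$ such that, if $\|e^{it\Delta}u_0\|_{X(T)}\leq\delta$,
then exactly one solution with datum $u_0$ satisfies
$\|u\|_{X(T)}\leq2\delta$. This applies to $u_0=u_*$, for every $T$, when
$a$ is small.
\end{prop}

\begin{proof}
To estimate a Duhamel integral on $[t/4,t]$, use \eqref{Eqn:Str} for the
times $t'\geq t/16$ and the dispersive estimate for $t'\leq t/16$. This
bounds the $X(T)$ norm of the Duhamel integral of $f$ by
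$C\sup_{t\leq T}\|f\|_{L^{q'}([t/4,t])}$. The contraction principle now
applies, by \eqref{Eqn:Pointwise}. Finally \eqref{Eqn:Disp} gives
$\|e^{it\Delta}D^n\phi\|_{L^q(I_0)}\lesssim a2^{-\sigma|n|}$. By
\eqref{Eqn:Phi} and scaling, $\|e^{it\Delta}u_*\|_{X(T)}\lesssim a$.
\end{proof}

\section{Summary of the self-similar framework of \cite{KW} and \cite{JS}}
\label{sec:Sim}

For $t>0$ we make the change of variables
\begin{equation}\label{Eqn:Lens}
u(t,x)=(4t)^{-d/4}e^{i|y|^2/2}V(\tau,y),\qquad
y:=\frac x{2\sqrt t},\qquad\tau:=\frac14\log t .
\end{equation}
It preserves the $L^2$ norm, and a direct computation turns
\eqref{Eqn:NLS} into
\[
iV_\tau+\Delta V+|y|^2V=F(V).
\]
A real solution $R$ of
\begin{equation}\label{Eqn:Profile}
\Delta R+|y|^2R=|R|^pR
\end{equation}
therefore gives a solution of \eqref{Eqn:NLS} that is invariant under
\eqref{Eqn:Scaling}. The equation linearized at $R$ is
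$iV_\tau=AV+W\overline V$, where
\begin{equation}\label{Eqn:AW}
A:=-\Delta-|y|^2+\Big(1+\frac p2\Big)|R|^p,\qquad W:=\frac p2|R|^p .
\end{equation}
If $R$ is bounded, then $A$ is essentially self-adjoint on
$C_c^\infty(\R^d)$ by the Faris--Lavine theorem
\cite[Theorem X.38]{RS}. We denote its closure by $A$ as well.

For real $\gamma$, the function $e^{\gamma\tau}v$ solves the linearized
equation if and only if
\begin{equation}\label{Eqn:Eigen}
(A-i\gamma)v+W\overline v=0 .
\end{equation}
Suppose that $\gamma>0$ and $v\in L^2$. In the original variables this
perturbation has $L^2$ norm $t^{\gamma/4}\|v\|_{L^2}$, so it leaves no
trace at $t=0$. The observation of \cite{JS} is that such a mode should
generate new nonlinear solutions with the same datum.

For $m\geq0$, let $\mathcal H_m\subset L^2(\R^d)$ be the closed span of the
products of a radial function and a spherical harmonic of degree $m$. These
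spaces are mutually orthogonal. Each is invariant under complex conjugation
and under multiplication by bounded radial functions. If $R$ is radial,
each is also invariant under the resolvent of $A$, since the projection on
$\mathcal H_m$ is an average of rotations.

\section{Proof of non-uniqueness}\label{sec:Nonunique}

The proof rests on the following result, which is established in Section
\ref{sec:Profile}.

\begin{prop}[Unstable self-similar solutions]\label{prop:Key}
For every $a>0$ there is a radial classical solution $U$ of
\eqref{Eqn:NLS} on $(0,\infty)\times\R^d$, invariant under
\eqref{Eqn:Scaling}, such that
\begin{equation}\label{Eqn:Ubound}
|U(1,x)|\lesssim\langle x\rangle^{-d/2},\qquad
|\nabla U(1,x)|\lesssim\langle x\rangle^{1-d/2},
\end{equation}
and $U(t)\to u_*$ in $\mathcal S'$ as $t\to0$.

Let $k\geq1$ and $a\geq a_0(d,k)$. Then there are distinct integers
$m_1,\dots,m_k\geq1$, real numbers $\mu_j\geq\sqrt2$, and nonzero solutions
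$w_j\in C((0,\infty);\mathcal H_{m_j})$ of
\begin{equation}\label{Eqn:Lin}
iw_t+\Delta w=F'(U)w
\end{equation}
such that $Dw_j(4)=\mu_jw_j(1)$.
\end{prop}

In the rest of this section we deduce Theorem \ref{Thm:Main} from
Proposition \ref{prop:Key}.

By scaling, $|U(t,x)|\lesssim(\sqrt t+|x|)^{-d/2}$, and $\|U\|_{L^q(I_n)}$
is a finite number independent of $n$. The pointwise bound and the
convergence of $U(t)$ imply that $e^{-it\Delta}U(t)\to u_*$ in
$\mathcal S'$. Hence $U$ is a solution with datum $u_*$. Let
\[
\mathcal N:=\int_{I_0}e^{-it\Delta}F(U(t))\,dt .
\]
For $t\in I_0$, \eqref{Eqn:Ubound} gives
$|F(U)|\lesssim\langle x\rangle^{-2-d/2}$ and
$|\nabla F(U)|\lesssim\langle x\rangle^{-1-d/2}$. Therefore
$\mathcal N\in H^1\cap\dot H^{-\sigma}$. The same integral over $I_n$ is
equal to $D^n\mathcal N$, so
\begin{equation}\label{Eqn:USum}
U(t_N)=e^{it_N\Delta}\Big(u_*-i\sum_{n\geq N}D^n\mathcal N\Big).
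\end{equation}
The argument has five steps.

\begin{enumerate}

\item \textbf{Scaling}. The scaling \eqref{Eqn:Scaling} fixes $u_*$ and
multiplies $\|g\|_{\dot H^\sigma}$ by $\lambda^{-\sigma}$. Taking $\lambda$
to be a large power of $2$, we may assume that
$\|g\|_{\dot H^\sigma}\leq\epsilon$, where $\epsilon>0$ is chosen in step
(4). We will then solve on $(0,1]$.

\item \textbf{Splitting}. For $1\leq t\leq4$ we have
$|F'(U)|\lesssim\langle x\rangle^{-2}$. By \eqref{Eqn:Str}, applied on
short subintervals, the equation
\begin{equation}\label{Eqn:LinInhom}
iw_t+\Delta w=F'(U)w+f
\end{equation}
has a unique solution on $[1,4]$ for given $w(1)\in L^2$ and
$f\in L^{q'}([1,4])$, and
\begin{equation}\label{Eqn:LinEst}
\|w\|_{S([1,4])}\lesssim\|w(1)\|_{L^2}+\|f\|_{L^{q'}([1,4])}.
\end{equation}
Define a bounded real-linear operator on $L^2$ by
$\mathcal Mw(1):=Dw(4)$, where $w$ solves \eqref{Eqn:Lin}.

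We claim that $\mathcal M-De^{3i\Delta}$ is compact. Let $w^{(n)}$ solve
\eqref{Eqn:Lin} with $w^{(n)}(1)\rightharpoonup0$ in $L^2$. This sequence
is bounded in $L^\infty_tL^2_x$, and its time derivatives are bounded in
$L^\infty_tH^{-2}_x$. By Duhamel's formula and \eqref{Eqn:Smooth} it is
bounded in $L^2_tH^{1/2}(\Omega)$ for every ball $\Omega$. It also tends
weakly to zero in $L^2([1,4])$. By the Aubin--Lions lemma it tends strongly
to zero in $L^2([1,4]\times\Omega)$. Since $F'(U)$ decays at infinity,
$F'(U)w^{(n)}\to0$ in $L^1_tL^2_x$. This proves the claim.

Regard $L^2$ as a real Hilbert space and complexify it. Then
$De^{3i\Delta}$ is unitary. By the analytic Fredholm theorem
\cite[Theorem VI.14]{RS}, the spectrum of $\mathcal M$ outside the closed
unit disc is discrete. Choose $\rho\in(1,\sqrt2)$ such that the circle of
radius $\rho$ does not meet the spectrum. Let $P_-$ and $P_+$ be the Riesz
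projections for the parts of the spectrum inside and outside this circle.
They preserve the real space $L^2$ and, like $\mathcal M$, commute with
rotations. The operator $\mathcal M$ is invertible on the range of $P_+$,
and there are $\rho_-<\rho<\rho_+$ such that
\begin{equation}\label{Eqn:Dich}
\|\mathcal M^nP_-\|\lesssim\rho_-^n,\qquad
\|\mathcal M^{-n}P_+\|\lesssim\rho_+^{-n}\qquad(n\geq0).
\end{equation}
Let $E$ be the real span of $w_1(1),\dots,w_k(1)$. These are eigenvectors
of $\mathcal M$ with eigenvalues $\mu_j>\rho$, so $E$ lies in the range of
$P_+$. It has dimension $k$, and it contains no nonzero radial function. We
identify $E$ with $\R^k$.

\item \textbf{Iteration}. For functions on $(0,1]\times\R^d$ let
\[
\|w\|_Y:=\sup_{n\geq0}\rho^n\|w\|_{S(I_n)},\qquad
\|f\|_{Y'}:=\sup_{n\geq0}\rho^n\|f\|_{L^{q'}(I_n)}.
\]
Given $\beta\in E$ and $f\in Y'$, we construct a solution
$w=\mathcal L(\beta,f)$ of \eqref{Eqn:LinInhom} on $(0,1]$, depending
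linearly on $(\beta,f)$, with
\begin{equation}\label{Eqn:RightInv}
P_+w(1)=\beta,\qquad\|w\|_Y\lesssim\|\beta\|_{L^2}+\|f\|_{Y'}.
\end{equation}
Put $v_n:=D^{-n}w(t_n)$. Rescaling $I_n$ to $[1,4]$ leaves $U$ and the
norms in \eqref{Eqn:LinEst} unchanged. Hence a solution on $I_n$ satisfies
\begin{equation}\label{Eqn:Rec}
v_n=\mathcal Mv_{n+1}+h_n,\qquad
\|h_n\|_{L^2}\lesssim\rho^{-n}\|f\|_{Y'},
\end{equation}
where $h_n$ depends only on $f$, and linearly. The recurrence is solved by
\[
v_n:=\mathcal M^{-n}\beta-\sum_{0\leq j<n}\mathcal M^{j-n}P_+h_j
+\sum_{j\geq n}\mathcal M^{j-n}P_-h_j .
\]
We have $P_+v_0=\beta$, and \eqref{Eqn:Dich} gives
$\|v_n\|_{L^2}\lesssim\rho^{-n}(\|\beta\|_{L^2}+\|f\|_{Y'})$. Define $w$ on
$I_n$ to be the solution with $w(t_{n+1})=D^{n+1}v_{n+1}$. By
\eqref{Eqn:Rec} the pieces match at the times $t_n$. Now
\eqref{Eqn:RightInv} follows from \eqref{Eqn:LinEst}.

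\item \textbf{Contraction}. Let $u^l(t):=e^{it\Delta}g$. Since $q\leq4$ and
$\rho<\sqrt2$, \eqref{Eqn:Disp} gives
\[
\|u^l\|_{L^q(I_n)}\lesssim\epsilon\,4^{-n/q}\leq\epsilon\rho^{-n}.
\]
We look for $u=U+u^l+w$. Then $w$ must solve \eqref{Eqn:LinInhom} with
\[
f=G(w):=F(U+u^l+w)-F(U)-F'(U)w .
\]
Recall that $\|U\|_{L^q(I_n)}\lesssim1$. For $w,\widetilde w$ in the unit
ball of $Y$, \eqref{Eqn:Pointwise} and H\"older's inequality give
\begin{align*}
\|G(0)\|_{Y'}&\lesssim\epsilon,\\
\|G(w)-G(\widetilde w)\|_{Y'}&\lesssim
(\epsilon+\|w\|_Y+\|\widetilde w\|_Y)^\kappa\|w-\widetilde w\|_Y .
\end{align*}
Let $\|\beta\|_{L^2}\leq\epsilon$. If $C$ is large and then $\epsilon$ is
small, the map $w\mapsto\mathcal L(\beta,G(w))$ is a contraction of the
ball $\|w\|_Y\leq C\epsilon$. Its fixed point $w^\beta$ is Lipschitz in
$\beta$. We set
\[
u^\beta:=U+u^l+w^\beta .
\]

\item \textbf{Accounting}. The norm $\|u^\beta\|_{X(1)}$ is finite, and
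$w^\beta(t)\to0$ in $L^2$ as $t\to0$. We may therefore start Duhamel's
formula for $w^\beta$ at time $0$. Adding the formulas for $U$ and $u^l$,
we see that $u^\beta$ is a solution with datum $u_0$.

If $u^\beta(t)=u^{\beta'}(t)$ for some $t>0$, then
$w^\beta(1)=w^{\beta'}(1)$ by Proposition \ref{prop:Stab}. Applying $P_+$
gives $\beta=\beta'$. This proves (i). If $u_0$ and $u^\beta(t)$ are
radial, then by the same proposition $w^\beta(1)$ is radial. So is
$\beta=P_+w^\beta(1)$, and hence $\beta=0$. This proves (iii).

For (ii), consider the integral of $e^{-it'\Delta}F(u^\beta)$ over a
subinterval of $I_n$. It is $O(1)$ in $L^2$ by \eqref{Eqn:Str}, and
$O(2^{-n\sigma})$ in $\dot H^{-\sigma}$ by \eqref{Eqn:Disp} and H\"older's
inequality. It is therefore $O(2^{ns})$ in $\dot H^s$ for
$-\sigma\leq s<0$, and it depends continuously on the endpoints. Summing in
$n$ gives the continuity in $\dot H^s$. Finally
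\[
u^\beta-e^{it\Delta}u_0=(U-e^{it\Delta}u_*)+w^\beta .
\]
The last term is bounded in $L^2$. The $\Bes$ norm of the other one does
not depend on $t$, and it is finite by \eqref{Eqn:USum} and
\eqref{Eqn:Sums}. Theorem \ref{Thm:Main} is proved.

\end{enumerate}

\section{Proof of exponential instability in $L^2$}\label{sec:Exp}

We prove Theorem \ref{Thm:Exp} and Corollary \ref{Cor:Dense} together. Let
$a\geq a_0(d,1)$ and $u_0=\chi u_*+h$ with $h\in H^1$. By \eqref{Eqn:Phi},
$u_0-u_*\in\dot H^\sigma$. After the scaling of step (1) we have
\[
u_0=\sum_{n\geq-n_0}D^n\phi+h
\]
for some $n_0$ and a new $h\in H^1$, and the solutions $u^\beta$ are
defined on $(0,1]$. Constants may depend on $u_0$.

\subsection{Removal of the smallest scales}

Let $\ell\geq2$ be an integer to be chosen, and let $N$ be large. Define
the free solution
\[
\zeta_N(t):=e^{it\Delta}\sum_{n\geq\ell N}D^n(\phi-i\mathcal N).
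\]
It does not depend on $\beta$. By \eqref{Eqn:USum}, the function
$u^\beta(t_N)-\zeta_N(t_N)$ is equal to
\[
e^{it_N\Delta}\Big(h+\sum_{-n_0\leq n<\ell N}D^n\phi
-i\sum_{N\leq n<\ell N}D^n\mathcal N\Big)+w^\beta(t_N).
\]
Hence \eqref{Eqn:Sums} gives
\begin{equation}\label{Eqn:Mass}
\|u^\beta(t_N)-\zeta_N(t_N)\|_{L^2}^2\lesssim\ell N .
\end{equation}

Next let $t\geq t_N$ and $n\geq N+1$. The dispersive estimate gives
$\|e^{it\Delta}D^n\phi\|_{L^q}\lesssim t^{-\sigma}2^{-n\sigma}$, and also
\[
\|e^{it\Delta}D^n\mathcal N\|_{L^q}
\lesssim\int_{I_n}|t-t'|^{-\sigma}\|F(U(t'))\|_{L^{q'}}\,dt'
\lesssim t^{-\sigma}2^{-n\sigma}.
\]
We sum over $n\geq\ell N$ and integrate in time, using $\sigma q=2$:
\[
\|\zeta_N\|_{L^q([t_N,1])}\lesssim2^{-(\ell-1)N\sigma}.
\]
On the other hand $\|u^\beta\|^q_{L^q([t_N,1])}\leq C_1N$, where $C_1$ does
not depend on $\ell$. Fix $\ell$ so large that
\[
e^{C_0(1+C_1N)}\|\zeta_N\|_{L^q([t_N,1])}\leq2^{-N}
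\]
for all large $N$. We apply Proposition \ref{prop:Stab} with
$\zeta=-\zeta_N$. It gives a solution $u_N^\beta$ on $[t_N,1]$ with
\begin{equation}\label{Eqn:Approx}
u_N^\beta(t_N)=u^\beta(t_N)-\zeta_N(t_N),\qquad
\|u_N^\beta-u^\beta+\zeta_N\|_{S([t_N,1])}\leq2^{-N}.
\end{equation}
By \eqref{Eqn:Mass} this is an $L^2$ solution. Its mass and
$\|u_N^\beta\|^q_{L^q([t_N,1])}$ are both at most $C_2N$, for some constant
$C_2$.

\subsection{Proof of Theorem \ref{Thm:Exp}}

Fix $a=a_0(d,1)$, $u_0=\chi u_*$, and one $\beta\neq0$. The wave $\zeta_N$
cancels in the difference $u_N^\beta-u_N^0$. Thus \eqref{Eqn:Approx} gives
\[
\|u_N^\beta(t_N)-u_N^0(t_N)\|_{L^2}
=\|w^\beta(t_N)-w^0(t_N)\|_{L^2}\lesssim\rho^{-N}.
\]
Since $P_+(w^\beta(1)-w^0(1))=\beta$, it also gives
\[
\|u_N^\beta(1)-u_N^0(1)\|_{L^2}
\geq\frac{\|\beta\|_{L^2}}{\|P_+\|}-2^{1-N}.
\]
Given a large $M$, take $N=\lfloor M/(2C_2)\rfloor$. Translate and rescale
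so that $[t_N,1]$ becomes $[0,1]$. This changes none of the norms involved.
Finally replace the two data by Schwartz functions which are close enough
in $L^2$. By Proposition \ref{prop:Stab} the estimates persist, and the
theorem follows.

\subsection{Proof of Corollary \ref{Cor:Dense}}

We may assume that $-\sigma\leq s<0$. Given $h'\in H^1$, the function
$h'+\sum_{n\geq j}D^n\phi$ has the form $\chi u_*+h$ with $h\in H^1$. It
tends to $h'$ in $H^s$ as $j\to\infty$. This proves the density.

For a datum of this form, $u^\beta\in C([0,1];H^s)$ by Theorem
\ref{Thm:Main}(ii). Moreover
$\|\zeta_N(t)\|_{\dot H^s}\lesssim2^{\ell Ns}$, which tends to zero. By
\eqref{Eqn:Approx} and the uniform continuity of $u^\beta$, we conclude
that $u_N^\beta(t_N+t)\to u^\beta(t)$ in $C([0,\frac12];H^s)$. As above,
the data of these $L^2$ solutions may be replaced by Schwartz functions.
Undoing the scaling completes the proof.

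\section{Proof of the existence of unstable self-similar solutions}
\label{sec:Profile}

It remains to prove Proposition \ref{prop:Key}. Write $r:=|y|$ and
$z:=r^2/2$. If $\mathcal Y$ is a spherical harmonic of degree $m$, a
computation gives
\begin{equation}\label{Eqn:Radial}
(\Delta+|y|^2)\big(r^{-d/2}\psi(z)\mathcal Y\big)
=2z\,r^{-d/2}\Big(\psi''+\psi-\frac{c_m}{4z^2}\psi\Big)\mathcal Y,
\end{equation}
where $c_m:=m(m+d-2)+\frac14d(d-4)$. In particular $R=r^{-d/2}\psi(z)$
solves \eqref{Eqn:Profile} for $r>0$ if and only if
\begin{equation}\label{Eqn:ODE}
\psi''+\psi=\frac{(c_0+|\psi|^p)\psi}{4z^2}.
\end{equation}
For a real solution of \eqref{Eqn:ODE} we set
$\Gamma:=(\psi^2+\psi'^2)^{1/2}$.

\subsection{Construction of the profile}

We use a shooting argument, in the spirit of \cite{KW}. It needs the
following lemma, whose proof is given below.

\begin{lem}\label{Lem:Trap}
There is $L=L(d)\geq1$ with the following property. Let $B\geq0$ and
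$Z\geq L(1+B^{p/2})$. Let $\psi$ solve \eqref{Eqn:ODE} near some
$z_1\geq Z$, with $\Gamma(z_1)=B$. Then $\psi$ extends to $[Z,\infty)$, and
$B/2\leq\Gamma\leq2B$ there.
\end{lem}

For $\alpha\geq0$ let $R_\alpha$ be the maximal radial $C^2$ solution of
\eqref{Eqn:Profile} with $R_\alpha(0)=\alpha$. It is obtained by
contraction from
\[
R(r)=\alpha+\int_0^rr_1^{1-d}\int_0^{r_1}r_2^{d-1}
\big(|R|^pR-r_2^2R\big)(r_2)\,dr_2\,dr_1 .
\]
It depends continuously on $\alpha$ in $C^1_{loc}$, and it continues as
long as it stays bounded. Let $\mathcal A$ be the set of $\alpha\geq0$ such
that $R_\alpha$ is global and the corresponding $\psi$ is bounded. Clearly
$0\in\mathcal A$.

Let $\alpha\in\mathcal A$. By \eqref{Eqn:ODE},
\begin{equation}\label{Eqn:Cook}
\frac d{dz}\big[(\psi+i\psi')e^{iz}\big]=i(\psi''+\psi)e^{iz}=O(z^{-2}).
\end{equation}
So $(\psi+i\psi')e^{iz}$ has a limit $be^{i\vartheta}$ with
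$b=b(\alpha)\geq0$, and
\begin{equation}\label{Eqn:Asymp}
\psi(z)=b\cos(z-\vartheta)+O(z^{-1}),\qquad\Gamma(z)\to b .
\end{equation}
Letting $z_1\to\infty$ in Lemma \ref{Lem:Trap}, we find
\begin{equation}\label{Eqn:Amp}
\frac b2\leq\Gamma(z)\leq2b\qquad\text{for }z>L(1+b^{p/2}).
\end{equation}

We claim that $\mathcal A$ is open in $[0,\infty)$ and that $b$ is
continuous on it. Choose $z_1\geq L(1+(b+1)^{p/2})$ with $\Gamma(z_1)<b+1$.
This inequality persists for nearby values of $\alpha$. For those values
Lemma \ref{Lem:Trap} bounds $\psi$ uniformly on $[z_1,\infty)$. Thus they
belong to $\mathcal A$, and the convergence given by \eqref{Eqn:Cook} is
uniform. The claim follows.

Let $[0,\alpha_*)$ be the component of $0$ in $\mathcal A$. We show that
$b$ is unbounded on it. Suppose instead that $b\leq B$ there, and define
$r_B$ by $r_B^2=4L(1+B^{p/2})$. By \eqref{Eqn:Amp},
$|R_\alpha|\leq2Br^{-d/2}$ for $r\geq r_B$. Suppose that $|R_\alpha|$ has a
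positive maximum at an interior point of the ball $|y|\leq r_B$. At that
point $R_\alpha\Delta R_\alpha\leq0$, so \eqref{Eqn:Profile} gives
$|R_\alpha|^p\leq r_B^2$. It follows that
\[
|R_\alpha(y)|\leq C(B)\langle y\rangle^{-d/2}\qquad
(0\leq\alpha<\alpha_*).
\]
At $y=0$ this shows that $\alpha_*<\infty$. By continuous dependence
$R_{\alpha_*}$ obeys the same bound, so $\alpha_*\in\mathcal A$. This is
impossible because $\mathcal A$ is open.

Since $b(0)=0$, for every $a>0$ we can now choose $\alpha\in\mathcal A$
with $b(\alpha)=2a$. Let $R:=R_\alpha$ and
\[
U(t,x):=e^{-i\vartheta}(4t)^{-d/4}e^{i|y|^2/2}R(y)
=|x|^{-d/2}e^{i(z-\vartheta)}\psi(z),\qquad z=\frac{|x|^2}{8t}.
\]
This is a radial self-similar solution of \eqref{Eqn:NLS}. The bounds
\eqref{Eqn:Ubound} hold because $R\in C^2$ and $\Gamma$ is bounded at
infinity. For fixed $x\neq0$, \eqref{Eqn:Asymp} gives
\[
U(t,x)=a|x|^{-d/2}\big(1+e^{-2i\vartheta}e^{i|x|^2/(4t)}+o(1)\big)
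\qquad(t\to0).
\]
Also $|U|\leq C(a)|x|^{-d/2}$. By dominated convergence and the
Riemann--Lebesgue lemma in the variable $|x|^2$, we obtain $U(t)\to u_*$ in
$\mathcal S'$. This proves the first part of Proposition \ref{prop:Key}.

\subsubsection{Proof of Lemma \ref{Lem:Trap}}

The case $B=0$ is trivial. Let
\[
\mathcal G:=c_0\psi^2+\frac2{p+2}|\psi|^{p+2},\qquad
\mathcal E:=\Gamma^2-\frac{\mathcal G}{4z^2}.
\]
By \eqref{Eqn:ODE}, $\mathcal E'=\mathcal G/(2z^3)$. Consider a subinterval
of $[Z,\infty)$ containing $z_1$ on which $\Gamma\leq2B$. There
$|\mathcal G|\leq C(d)(1+B^p)B^2$, and therefore
\[
|\Gamma^2-B^2|\leq C(d)\frac{(1+B^p)B^2}{Z^2}\leq C(d)\frac{B^2}{L^2}.
\]
If $L$ is large, the lemma follows by a continuity argument.

\subsection{Proof of the linear instability}

Let $A$ and $W$ be defined by \eqref{Eqn:AW}, with the profile $R$ just
constructed. The function $W$ is nonnegative, radial and continuous, and it
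tends to zero at infinity. We write $\langle f,g\rangle:=\int f\overline g$
and $\|f\|:=\|f\|_{L^2}$. Two lemmas are needed.

\begin{lem}[Instability criterion]\label{Lem:Crit}
Let $\varphi\in C_c^\infty\cap\mathcal H_m$ satisfy $\|\varphi\|=1$ and
\begin{equation}\label{Eqn:Crit}
\gamma_0:=\tfrac12\langle W\varphi,\varphi\rangle>\|A\varphi\| .
\end{equation}
Then \eqref{Eqn:Eigen} has a nonzero solution $v\in\mathcal H_m$, in the
domain of $A$, for some $\gamma>\gamma_0$.
\end{lem}

\begin{lem}[Test functions]\label{Lem:Test}
Let $k\geq1$. If $a$ is large enough, depending on $d$ and $k$, there are
$k$ distinct integers $m\geq1$ for each of which some
$\varphi\in C_c^\infty\cap\mathcal H_m$ with $\|\varphi\|=1$ satisfies
\eqref{Eqn:Crit} with $\gamma_0\geq1$.
\end{lem}

Assume these for the moment. For each of the $k$ values of $m$ we obtain a
solution $v$ of \eqref{Eqn:Eigen} with $\gamma\geq1$. Let
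\[
w(t,x):=e^{-i\vartheta}(4t)^{-d/4}e^{i|y|^2/2}\,t^{\gamma/4}v(y).
\]
Then $w\in C((0,\infty);\mathcal H_m)$. By \eqref{Eqn:Lens} it solves
\eqref{Eqn:Lin} in the sense of distributions. Since $F'(U)w$ is locally
bounded in time with values in $L^2$, it also satisfies Duhamel's formula.
Finally $Dw(4)=4^{\gamma/4}w(1)$ and $4^{\gamma/4}\geq\sqrt2$. This
completes the proof of Proposition \ref{prop:Key}.

\subsubsection{Proof of Lemma \ref{Lem:Crit}}

All operators act on $\mathcal H_m$. For $\gamma>0$ let
\[
K(\gamma):=W^{1/2}(A-i\gamma)^{-1}W^{1/2}.
\]
The resolvent maps $L^2$ boundedly into $H^2_{loc}$, and $W$ vanishes at
infinity. So $K(\gamma)$ is compact, by Rellich's theorem. It is continuous
in $\gamma$ for the operator norm, and
$\|K(\gamma)\|\leq\|W\|_{L^\infty}/\gamma$.

We first show that $\|K(\gamma_0)\|>1$. Let $f:=W^{1/2}\varphi$ and
$v_0:=(A-i\gamma_0)^{-1}W\varphi$. Then $\|f\|^2=2\gamma_0$, and
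\[
\operatorname{Im}\langle K(\gamma_0)f,f\rangle
=\operatorname{Im}\langle v_0,(A-i\gamma_0)v_0\rangle=\gamma_0\|v_0\|^2 .
\]
On the other hand
\[
2\gamma_0=\langle W\varphi,\varphi\rangle
=\langle v_0,(A+i\gamma_0)\varphi\rangle
\leq\|v_0\|\big(\|A\varphi\|^2+\gamma_0^2\big)^{1/2}.
\]
Combining these with \eqref{Eqn:Crit}, we get
\[
\|K(\gamma_0)\|\geq\frac{\gamma_0\|v_0\|^2}{\|f\|^2}
\geq\frac{2\gamma_0^2}{\|A\varphi\|^2+\gamma_0^2}>1 .
\]
By continuity there is $\gamma>\gamma_0$ such that $K:=K(\gamma)$ has norm
exactly $1$.

We now turn this singular value into an eigenvalue, as in Takagi's
factorization of complex symmetric matrices. Define the antilinear map
$\mathcal Bf:=K\overline f$. Since $A$ and $W$ commute with complex
conjugation, $\overline{K\overline f}=K^*f$. Hence $\mathcal B^2=KK^*$. By
compactness there is $f_1\neq0$ with $\mathcal B^2f_1=f_1$. If
$\mathcal Bf_1\neq f_1$, let $f_2:=f_1-\mathcal Bf_1$. Otherwise let
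$f_2:=if_1$. In both cases $f_2\neq0$ and $\mathcal Bf_2=-f_2$. Set
\[
v:=-(A-i\gamma)^{-1}W^{1/2}\overline{f_2}.
\]
Then $W^{1/2}v=-\mathcal Bf_2=f_2$, so $v\neq0$. Moreover
$(A-i\gamma)v=-W^{1/2}\overline{f_2}=-W\overline v$, which is
\eqref{Eqn:Eigen}.

\subsubsection{Proof of Lemma \ref{Lem:Test}}

It suffices to prove that every sequence of values $b=2a\to\infty$ has a
subsequence along which the conclusion eventually holds. Let
\[
Z:=3Lb^{p/2},\qquad \eta:=\frac{b^p}{4Z^2}=\frac1{36L^2},\qquad
\Psi_b(x):=\frac{\psi(Z+x)}b\quad(x\in\R,\ x>-Z).
\]
Let $b\geq1$ and $x\geq-Z/4$. Then \eqref{Eqn:Amp} gives
$\frac14\leq\Psi_b^2+\Psi_b'^2\leq4$, and \eqref{Eqn:ODE} gives
$|\Psi_b''|\leq C(d)$. After passing to a subsequence, $\Psi_b\to\Psi$ in
$C^1_{loc}(\R)$. The limit has a Lipschitz derivative and satisfies
\[
\tfrac14\leq\Psi^2+\Psi'^2\leq4\qquad\text{on }\R .
\]
The translates of $\Psi$ are therefore precompact in $C^1([0,\frac14])$,
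and none of their limits vanishes identically. So there is $\delta>0$ such
that
\begin{equation}\label{Eqn:Thick}
\int_J|\Psi|^p\geq\delta\qquad\text{for every interval $J$ of length }
\tfrac14 .
\end{equation}

Consider the one-dimensional operator
\[
H:=-\partial_x^2+\Big(1+\frac p2\Big)\eta|\Psi|^p\qquad\text{on }L^2(\R),
\]
and let $e_0$ be the bottom of its spectrum. Since $p\leq2$, the potential
takes values in $[0,8\eta]$. Hence $0\leq e_0\leq\frac29$. By Weyl's
criterion there is $\theta\in C_c^\infty(\R)$ with
\begin{equation}\label{Eqn:Weyl}
\|\theta\|=1,\qquad
\|(H-e_0)\theta\|<\min\Big(1,\frac{p\eta\delta}4\Big).
\end{equation}
In particular $\|\theta'\|^2\leq\langle H\theta,\theta\rangle\leq2$.

We claim that
\begin{equation}\label{Eqn:Lower}
\int_\R|\Psi|^p|\theta|^2\geq\delta .
\end{equation}
Indeed, for $x,x'$ in an interval $J$ of length $\frac14$ we have
$|\theta(x)|^2\leq2|\theta(x')|^2+\frac12\int_J|\theta'|^2$. Multiply by
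$|\Psi(x')|^p$, integrate over $x,x'\in J$, and use \eqref{Eqn:Thick}. This
gives
\[
\int_J|\theta|^2\leq\frac1{2\delta}\int_J|\Psi|^p|\theta|^2
+\frac18\int_J|\theta'|^2 .
\]
Summing over a partition of $\R$ proves \eqref{Eqn:Lower}.

We now choose the angular degree so that the centrifugal term cancels
$e_0-1$. For $1\leq j\leq k$ let
\[
m:=\big\lfloor2Z\sqrt{1-e_0}\big\rfloor+j,
\qquad\text{so that}\qquad\frac{c_m}{4Z^2}\to1-e_0 .
\]
Let $\mathcal Y$ be a spherical harmonic of degree $m$, of norm one on the
sphere, and let
\[
\varphi(y):=\sqrt{2Z}\,r^{-d/2}\,\theta(z-Z)\,\mathcal Y(y/r).
\]
For large $b$ this function belongs to $C_c^\infty\cap\mathcal H_m$. We
have $r^{-d}r^{d-1}dr=dz/(2z)$, and $z/Z\to1$ uniformly on the support of
$\varphi$. Hence $\|\varphi\|\to1$. By \eqref{Eqn:Radial} and the identity
$|R|^p=|\psi|^p/(2z)$,
\[
A\varphi=2z\sqrt{2Z}\,r^{-d/2}\Big(-\theta''-\theta
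+\frac{c_m+(1+\frac p2)|\psi|^p}{4z^2}\,\theta\Big)\mathcal Y,
\qquad W=2z\cdot\frac p2\cdot\frac{|\psi|^p}{4z^2},
\]
where $\theta$ is evaluated at $x=z-Z$. On the support of $\theta$, the
function $|\psi|^p/(4z^2)$ converges uniformly to $\eta|\Psi|^p$. Therefore
\eqref{Eqn:Weyl} and \eqref{Eqn:Lower} give
\begin{align*}
\lim\frac{\|A\varphi\|}{2Z}&=\|(H-e_0)\theta\|<\frac{p\eta\delta}4,\\
\lim\frac{\langle W\varphi,\varphi\rangle}{4Z}
&=\frac{p\eta}4\int_\R|\Psi|^p|\theta|^2\geq\frac{p\eta\delta}4 .
\end{align*}
Thus $\varphi/\|\varphi\|$ satisfies \eqref{Eqn:Crit} for all large $b$ in
the subsequence, and $\gamma_0\to\infty$. This holds for each of the $k$
values of $j$, and the lemma is proved.

\end{document}
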